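\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\real{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\D{\mathcal{D}}
\def\diam{\operatorname{diam}}
\def\dist{\operatorname{dist}}

\begin{document}

\title{The diameter of a polyhedron and the precision of its data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kalai and Kleitman (1992) proved that a $d$-dimensional polyhedron with $n$ facets has diameter at most $n^{O(\log d)}$. The known bounds that exploit the numerical data are exponential in the number of digits.

We show that the exponent can be taken to be $O(\sqrt{\log h})$, where $h\ge2$ is, essentially, the number of base-$n$ digits needed to tell a zero slack from a positive one. The exponent is thus $O(\sqrt{\log n})$ for constraint matrices of polynomial bit size, and $O(\sqrt{\log\log n})$ for integer systems with quasi-polynomial subdeterminants. Both follow from a theorem that holds for every real polyhedron, about bases that are feasible up to a given tolerance.
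\end{abstract}

\section{Introduction}

The following question goes back to the first years of linear programming:

\begin{quote}
How many edges may be needed to join two vertices of a $d$-dimensional polyhedron with $n$ facets?
\end{quote}

For a given polyhedron this number is its \emph{diameter}. The answer $n-d$ proposed by Hirsch was refuted by Klee and Walkup~\cite{KW} for unbounded polyhedra and by Santos~\cite{Santos} for polytopes. A disproof of the weaker \emph{polynomial Hirsch conjecture} has recently been announced by OpenAI~\cite{OpenAI}. It remains to understand how fast the exponent of $n$ can grow, and what makes it grow.

Our main result (Theorem~\ref{thm:main}) bounds this exponent in terms of the precision at which the polyhedron is examined. The exponent is at most a constant times the square root of the logarithm of the number of digits used. Bounds for the exact diameter follow (Corollaries~\ref{coro:slack} and~\ref{coro:bits}). All logarithms are in base two.

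\subsection*{The simplex method, tolerances and bit size}

The simplex method moves from one feasible basis to another by exchanging one constraint at a time. The diameter is a lower bound for its worst-case number of steps, whatever the pivot rule.

Precision enters in two ways. In complexity theory the input consists of rational numbers, and running times are measured against their bit size. In practice, a constraint is regarded as tight when its slack is below a tolerance. So it is natural to ask for diameter bounds in terms of the number of digits, and to ask whether long paths can be forced on an algorithm that ignores very small slacks.

\subsection*{Brief history of the upper bounds}

Two general bounds are classical: one of order $2^dn$, due to Larman~\cite{Larman}, and the bound $n^{O(\log d)}$ of Kalai and Kleitman~\cite{KK}. The second was sharpened by Todd~\cite{Todd}, by Sukegawa~\cite{Sukegawa} and by Liu, Ge and Ye~\cite{LGY}, but its exponent has remained of order $\log d$. Eisenbrand, H\"ahnle, Razborov and Rothvo\ss~\cite{EHRR} showed that both classical bounds need only the connectivity of faces.

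A second group of results uses the numbers. The diameter is polynomial for totally unimodular matrices (Dyer and Frieze~\cite{DF}). More generally, it is polynomial in $d$ and the largest subdeterminant of an integer constraint matrix (Bonifas et al.~\cite{Bonifas}, Dadush and H\"ahnle~\cite{DH}). The work closest to ours is that of Kitahara and Mizuno~\cite{KM}, whose bound is polynomial in $n$ and the ratio between the largest and smallest positive slacks at vertices. All these bounds are polynomial in a numerical parameter, so they are exponential in its number of digits. In our bound the slack ratio $\Gamma$ enters the exponent only through $\sqrt{\log\log\Gamma}$.

\subsection*{Our bound}

Throughout the paper
\[
P=\{\xi\in\real^d: s_i(\xi)\ge0\text{ for all } i\in[n]\},\qquad d\ge 1,\ n\ge2,
\]
is a polyhedron with at least one vertex, given by affine \emph{slack functions} $s_i$. It need not be bounded or simple, and inequalities may be redundant. We scale the $s_i$ so that $s_i(v)\le1$ at every vertex $v$. The \emph{rank} of a subset of $[n]$ is the rank of the linear parts of its slack functions. A \emph{basis} is a $d$-subset of rank $d$.

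\begin{definition}
A basis $B$ is \emph{$\delta$-feasible} if $\sum_{i\in B}s_i(\xi)\le\delta$ for some $\xi\in P$. The graph $G_\delta$ has the $\delta$-feasible bases as nodes, two of them being adjacent if they differ in one element.
\end{definition}

Thus $G_0$ is the usual graph of feasible bases and pivots, and $G_\delta=G_0$ for small $\delta$.

\begin{theorem}
\label{thm:main}
There is an absolute constant $C$ such that, for every $P$ and every $\delta\in(0,1]$,
\[
\diam G_\delta\le n^{C\sqrt{\log h}},\qquad\text{where}\quad h=2+\frac{\log(1/\delta)}{\log n}.
\]
\end{theorem}

In particular, at any inverse-polynomial tolerance every polyhedron satisfies a polynomial bound. The proof has two ingredients, which communicate through the following notion.

\begin{definition}
A \emph{$k$-clock} is a set $X\subset[1,\infty)^n$ with a \emph{time} function $t:X\to\Z$, such that $t(X\cap R)$ is a (possibly empty) interval of integers whenever $R$ is an intersection of at most $k$ closed half-spaces.

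A \emph{window of order $j\le k$} is a pair $(R,I)$, where $R$ is an intersection of $j$ closed half-spaces and $I\subset t(X\cap R)$ is a finite nonempty interval of integers. Its \emph{length} is $|I|$, and its \emph{points} are the $x\in X\cap R$ with $t(x)\in I$. A \emph{subwindow} is a window obtained by adding half-spaces and shrinking $I$. A window is \emph{narrow} if $x_i<2x_i'$ for all $i$ and all of its points $x,x'$.
\end{definition}

The first ingredient, proved in Section~\ref{sec:clock}, turns a polyhedron into a clock. Roughly, $X$ is the $k$-skeleton of $P$ and $t$ is the distance to a fixed basis.

\begin{theorem}
\label{thm:reduction}
Let $P$, $\delta$ and $h$ be as in Theorem~\ref{thm:main}, and let $k\ge1$. There is a $k$-clock in $\real^n$ such that:
\begin{enumerate}
\item Some window of order one has its points in $[1,2n^h]^n$ and has length at least $\diam(G_\delta)/(2^{k+3}n)$.
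\item Every narrow window has length at most three.
\end{enumerate}
\end{theorem}

The second ingredient does not mention polyhedra. Its proof takes Sections~\ref{sec:zoom} and~\ref{sec:lowering}.

\begin{theorem}
\label{thm:clock}
There is an absolute constant $K$ with the following property. Let $h\ge2$, let $a$ be an integer with $12\le a\le\log n$ and $h\le2^{a^2}$, and let $k=\lceil640\,a\log n\rceil$. In any $k$-clock, a window of order one with points in $[1,2n^h]^n$ and length at least $4(2K)^k$ has a narrow subwindow of length at least four.
\end{theorem}

In Section~\ref{sec:exact} we combine the two and derive bounds for the graph of $P$ itself. The \emph{slack ratio} of $P$ is the least $\Gamma\ge1$ such that $s_i(u)\le\Gamma s_i(v)$ for all $i$ and all vertices $u,v$ with $s_i(v)>0$.

\begin{corollary}
\label{coro:slack}
The diameter of $P$ is at most
\[
n^{O\left(\sqrt{\log(2+\log\Gamma/\log n)}\right)}.
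\]
If $P$ has dimension $d$ and $n>d$ facets, both occurrences of $n$ can be replaced by $2(n-d)$.
\end{corollary}

\begin{corollary}
\label{coro:bits}
Let $P=\{\xi:A\xi\le b\}$, where $A$ is an integer $n\times d$ matrix.
\begin{enumerate}
\item If $b$ is integral and all minors of $(A\,|\,b)$ have absolute value at most $\Delta$, then the diameter of $P$ is at most $n^{O(\sqrt{\log(2+\log\Delta/\log n)})}$.
\item If the entries of $A$ have absolute value at most $2^L$, with $L\ge1$, then for every real $b$ the diameter of $P$ is at most $n^{O(\sqrt{\log(nL)})}$.
\end{enumerate}
\end{corollary}

For example, $\Delta\le\exp((\log n)^{O(1)})$ gives diameter $n^{O(\sqrt{\log\log n})}$. Matrices of polynomial bit size give $\exp(O(\log^{3/2}n))$, where the Kalai--Kleitman bound is $\exp(O(\log^2n))$.

\subsection*{Discussion}

Corollary~\ref{coro:slack} says what a polyhedron of large diameter must look like. If its diameter is $n^\alpha$ with $\alpha$ large, then the values of one slack function at the vertices must range over $2^{\Omega(\alpha^2)}$ powers of $n$.

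The result of~\cite{OpenAI} shows that the exponent in Theorem~\ref{thm:main} cannot be made constant. We know that work only through the accounts in~\cite{BDM,CW}, we do not know the slack ratio of its polytopes, and none of our proofs uses it.

Our results fall short of determining the order of growth of the diameter. We have no matching lower bound. For real data with $\log h\ge\log^2d$ we do not improve on Kalai and Kleitman. The paths we obtain need not be monotone, the proof gives no pivot rule, and the constants are very large. In particular, we leave open:

\begin{question}
Is the diameter of $P$ bounded by a polynomial in $n$ and $\log\Gamma$?
\end{question}

Three ideas in the proof have a history. Using the distance from a fixed vertex as time, and comparing the two ends of a time interval, come from~\cite{KK} and~\cite{EHRR}. Finding small pieces of a convex set by slicing it with half-spaces is the theme of dentability in Banach spaces~\cite{Rieffel}. The combinatorial abstraction of~\cite{EHRR} keeps the connectivity of faces only. We keep the connectivity of all regions cut out by a few half-spaces, and this gives access to the sizes of the slacks.

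\section{From polyhedra to clocks}
\label{sec:clock}

\subsection{Two classical facts}

The bounds of Larman and of Kalai and Kleitman hold in the following generality.

\begin{lemma}[Eisenbrand, H\"ahnle, Razborov, Rothvo\ss~\cite{EHRR}]
\label{lemma:ehrr}
Let $G$ be a graph whose nodes are $j$-subsets of $[n]$, with $j\ge1$. Suppose that any two nodes $B,B'$ are joined by a path all of whose nodes contain $B\cap B'$. Then
$\diam G\le\min\{2^{j-1}n,\ n^{1+\log j}\}$.
\end{lemma}

The second fact is the connectivity of faces, which we need with a tolerance. For $\xi\in P$ let $T(\xi)=\{i:s_i(\xi)=0\}$. Call $Y\subset[n]$ \emph{good} if $\sum_{i\in Y}s_i\le\delta$ at some point of $P$. The minimum of this sum is attained at a vertex $v$, and then $Y\cup T(v)$ is good and has rank $d$. Every basis inside a good set is $\delta$-feasible. By basis exchange, two bases inside the same good set are joined in $G_\delta$ by a path of length at most $d$ whose nodes contain their intersection.

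\begin{lemma}
\label{lemma:links}
Any two nodes $B,B'$ of $G_\delta$ are joined by a path whose nodes contain $B\cap B'$. Consequently, $\diam G_\delta\le n^{1+\log d}$, and $\dist(B,B')\le2^{j-1}n$ whenever $|B\cap B'|\ge d-j$.
\end{lemma}

\begin{proof}
Suppose $B\ne B'$, and put $f=B\cap B'$ and $s_f=\sum_{i\in f}s_i$. Choose vertices $v,v'$ minimizing the sums of slacks over $B$ and $B'$, respectively. From both of them we can descend along edges to the face where $s_f$ is minimal, and that face has a connected graph. This gives an edge path $v=v_0,\dots,v_r=v'$ with $s_f\le\delta$ at every vertex. The sets
\[
B\cup T(v),\quad f\cup T(v_0),\quad\dots,\quad f\cup T(v_r),\quad B'\cup T(v')
\]
are good, have rank $d$ and contain $f$. Two consecutive ones meet in a set of rank at least $d-1$. Extend $f$ to an independent $(d-1)$-subset of that intersection, and extend this to a basis in each of the two sets. These two bases are equal or adjacent. Exchanges inside the good sets complete the path.

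For the consequences, apply Lemma~\ref{lemma:ehrr} to $G_\delta$, and to the sets $B''\setminus f$ where $B''$ ranges over the nodes containing $f$.
\end{proof}

\subsection{The clock of a polyhedron}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Identify $P$ with its image under the injective affine map
\[
\xi\mapsto x,\qquad x_i=1+\frac n\delta\,s_i(\xi).
\]
Let $X$ be the union of the faces of dimension at most $k$. Equivalently, $x\in X$ if $x\in P$ and $T(x)$ has rank at least $d-k$. Fix nodes $B_0,B_1$ of $G_\delta$ at maximum distance. For $x\in X$, let $\tau(x)$ be the least value of $\dist(B_0,B)$ over all bases $B\subset T(v)$, where $v$ is a vertex of the smallest face containing $x$. Put
\[
Q=2^{k+2}n,\qquad t(x)=\lfloor\tau(x)/Q\rfloor.
\]

Suppose that two vertices $v,v'$ lie in a face of dimension at most $k+1$. Then $T(v)$ and $T(v')$ contain bases sharing at least $d-k-1$ elements. By Lemma~\ref{lemma:links}, any basis in $T(v)$ is within distance $2d+2^kn\le Q$ of any basis in $T(v')$. Hence
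\begin{equation}
\label{eq:lipschitz}
|t(x)-t(x')|\le1\quad\text{if $x,x'\in X$ lie in a face of dimension at most $k+1$.}
\end{equation}

We check that $(X,t)$ is a $k$-clock. Let $R$ be an intersection of at most $k$ half-spaces that meets $P$. The vertices of the polyhedron $P\cap R$ belong to $X$, and each of its edges lies in a face of $P$ of dimension at most $k+1$. Its graph is connected, so by~\eqref{eq:lipschitz} the times of its vertices form an interval. Now let $x\in X\cap R$. The smallest face of $P$ containing $x$ meets $R$ in a nonempty face of $P\cap R$, so it contains a vertex of $P\cap R$. Thus $t(x)$ is within one of that interval, and $t(X\cap R)$ is an interval too.

For part 1 take the half-space $R=\{\sum_is_i\le n\}$. It contains all vertices of $P$, and in $P\cap R$ we have $x_i\le1+n^2/\delta\le2n^h$. There are vertices $u,v$ such that $B_0\cup T(u)$ and $B_1\cup T(v)$ are good. Then $\tau(u)\le d$, so $t(u)=0$, and $\tau(v)\ge\diam G_\delta-d$. The window $(R,[0,t(v)])$ has a length $\ell$ with $\diam G_\delta\le Q\ell+d\le2Q\ell$.

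For part 2, fix a point $x$ of a narrow window and let $Z=\{i:x_i<2\}$. The slacks in $Z$ are smaller than $\delta/n$ at $x$, so $Z$ is good. Enlarge it to a good set $Y$ of rank $d$, and fix a basis $B^*\subset Y$.

Let $x'$ be any point of the window. Narrowness gives $T(x')\subset Z$. Let the vertex $v'$ and the basis $B'\subset T(v')$ attain $\tau(x')$. An independent set of at least $d-k$ elements of $T(x')$ extends both to a basis in $T(v')$ and to a basis in $Y$. So $\dist(B',B^*)\le2d+2^{k-1}n\le Q$. All values of $\tau$ on the window are therefore within $Q$ of $\dist(B_0,B^*)$, and $t$ takes at most three values there.
\end{proof}

\section{Shrinking a window with few cuts}
\label{sec:zoom}

From now until Section~\ref{sec:exact} we work in a fixed $k$-clock. We say that a window $W$ can be \emph{refined with $q$ cuts at cost $c$} to a window with some property if the following holds. Whenever $W$ has order at most $k-q$ and length at least $c\ell$, for a positive integer $\ell$, it has a subwindow with that property, of length at least $\ell$, obtained by adding at most $q$ half-spaces. In successive refinements, cuts add up and costs multiply.

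\subsection{Halving a divergence}

Let $\theta(r)=(\sqrt r-1)^2$. Fix weights $\omega_i\ge0$, and for positive vectors $x,y$ put
\[
\beta(x,y)=\sum_i\omega_i\sqrt{y_i}\;\theta(x_i/y_i)
=\sum_i\omega_i\Big(\frac{x_i}{\sqrt{y_i}}-2\sqrt{x_i}+\sqrt{y_i}\Big).
\]
For any fixed $y^0$, the function $g=\beta(\,\cdot\,,y^0)$ is convex and satisfies
\begin{equation}
\label{eq:bregman}
g(x)=g(y)+\nabla g(y)\cdot(x-y)+\beta(x,y).
\end{equation}

Two points far from $y$ may be opposite to one another, so that the segment between them passes through $y$. The next lemma says that three points cannot be pairwise opposite.

\begin{lemma}
\label{lemma:three}
Let $m>0$ and suppose that $\beta(z^j,y)\ge m/2$ for $j=1,2,3$. Then two of the $z^j$ span a segment on which $\beta(\,\cdot\,,y)\ge m/432$.
\end{lemma}

\begin{proof}
The function $\psi(u)=\theta(1+|u|)$ is even and convex, and $\psi(u/6)\ge\psi(u)/36$. From $\theta(1+u)=u^2/(1+\sqrt{1+u})^2$ we get $\psi(u)\le\theta(1+u)\le6\psi(u)$ for $u\ge-1$. So $N(v)=\sum_i\omega_i\sqrt{y_i}\,\psi(v_i/y_i)$ satisfies
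\[
N(x-y)\le\beta(x,y)\le6N(x-y).
\]
Let $\|\cdot\|$ be the seminorm with unit ball $\{N\le m/12\}$. Then $\|z^j-y\|\ge1$, while $\|v\|\ge1/6$ implies $N(v)\ge N(6v)/36\ge m/432$. It suffices to find two of the vectors $z^j-y$ whose segment stays at seminorm at least $1/6$.

Let $u^j=(z^j-y)/\|z^j-y\|$. Each point of the segment between $z^i-y$ and $z^j-y$ is a point of $[u^i,u^j]$ multiplied by a factor at least one. If the claim fails, then for each pair $i\ne j$ there is $\lambda\in[0,1]$ with $\|\lambda u^i+(1-\lambda)u^j\|<1/6$. This forces $|2\lambda-1|<1/6$, and so
\[
\|u^i+u^j\|\le2\|\lambda u^i+(1-\lambda)u^j\|+|1-2\lambda|\,\|u^i-u^j\|<\tfrac23 .
\]
But $2u^1=(u^1+u^2)+(u^1+u^3)-(u^2+u^3)$ has seminorm two, a contradiction.
\end{proof}

We now fix $K=5^{433}$.

\begin{lemma}
\label{lemma:halving}
Suppose that $\beta(x,y^0)\le m$ for all points $x$ of a window $W$, where $m>0$. Then $W$ can be refined with one cut at cost $K$ to a window on which $\beta(\,\cdot\,,y)\le m/2$, for some $y$ in the convex hull of the points of $W$.
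\end{lemma}

\begin{proof}
Let $W=(R,I)$ and $g=\beta(\,\cdot\,,y^0)$. We have $0\le g\le m$ on the convex hull of the points of $W$. We maintain two points $z,z'$ of $W$, chosen initially with their times at the two ends of $I$.

Let $y$ minimize $g$ on $[z,z']$. The half-space $S=\{x:\nabla g(y)\cdot(x-y)\ge0\}$ contains $z$ and $z'$. (If the gradient vanishes, no cut is needed.) So $(R\cap S,J)$ is a window, where $J$ is the interval between $t(z)$ and $t(z')$. Split $J$ into five consecutive parts, as equal as possible.

If $\beta(\,\cdot\,,y)\le m/2$ on the subwindow given by the first, third or fifth part, we stop. Otherwise each of these three subwindows has a point with $\beta(\,\cdot\,,y)>m/2$. By Lemma~\ref{lemma:three}, two of these points span a segment on which $\beta(\,\cdot\,,y)\ge m/432$. The segment lies in $S$, so~\eqref{eq:bregman} gives $g\ge g(y)+m/432$ on it. We take its ends as the new $z,z'$, discard $S$, and repeat. The new interval $J$ contains the second or the fourth part of the old one.

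The value $g(y)$ grows by at least $m/432$ in each round, so there are at most $433$ rounds. Each round divides the guaranteed length by five.
\end{proof}

\subsection{The radius of a window}

Let $p=1/h$, so that $0<p\le1/2$. For a positive vector $\sigma$ and $S\subset[n]$ write $\sigma^p(S)=\sum_{i\in S}\sigma_i^p$. A window has \emph{radius at most $m$ on $S$ about $\sigma$} if all its points satisfy
\[
\sum_{i\in S}\sigma_i^p\,\theta(x_i/\sigma_i)\le m.
\]
We omit $S$ when it is $[n]$, and omit $\sigma$ when any positive vector will do. The exponent $p$ is chosen so that coordinates between $1$ and $2n^h$ receive weights between $1$ and $2n$.

Repeated halving reduces the radius, except on the coordinates where the center drops.

\begin{lemma}
\label{lemma:zoom}
Let $W$ have radius at most $m>0$ on $S$ about $\sigma$, and let $q\ge1$. Then $W$ can be refined with $q$ cuts at cost $K^q$ to a window $W'$ with the following property. There is $y$ in the convex hull of the points of $W$ such that, with $E=\{i\in S:y_i<\sigma_i/4\}$:
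\begin{enumerate}
\item $\sigma^p(E)\le4m$, and $W'$ has radius at most $2^{1-q}m$ on $S\setminus E$.
\item $W'$ has radius at most $2^{1-q}m+\frac32\sigma^p(E)$ on $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\omega_i=\sigma_i^{p-1/2}$ for $i\in S$ and $\omega_i=0$ otherwise. The hypothesis says that $\beta(\,\cdot\,,\sigma)\le m$ on $W$. Applying Lemma~\ref{lemma:halving} $q$ times gives $W'$ and $y$ such that
\begin{equation}
\label{eq:zoom}
\sum_{i\in S}\sigma_i^p\sqrt{y_i/\sigma_i}\;\theta(x_i/y_i)\le2^{-q}m
\end{equation}
for all points $x$ of $W'$. By convexity $\beta(y,\sigma)\le m$. Since $\theta(y_i/\sigma_i)>1/4$ on $E$, we get $\sigma^p(E)\le4m$.

For $i\in S\setminus E$ we have $y_i^p\le2\sigma_i^p\sqrt{y_i/\sigma_i}$, because $p\le1/2$. So~\eqref{eq:zoom} gives part 1, with center $y$. For $i\in E$,
\[
\theta\Big(\frac{x_i}{\sigma_i}\Big)\le\frac{x_i}{\sigma_i}+1
\le2\,\frac{y_i}{\sigma_i}\,\theta\Big(\frac{x_i}{y_i}\Big)+2\,\frac{y_i}{\sigma_i}+1
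\le\sqrt{\frac{y_i}{\sigma_i}}\;\theta\Big(\frac{x_i}{y_i}\Big)+\frac32 .
\]
Part 2 follows, with the center that equals $\sigma$ on $E$ and $y$ elsewhere.
\end{proof}

\section{Lowering many coordinates at once}
\label{sec:lowering}

Lemma~\ref{lemma:zoom} fails to reduce the radius only when a substantial set of coordinates can be made smaller. A coordinate that has been halved $ah$ times has lost a factor $2^a$ of its weight, so this cannot go on forever. But paying a constant factor for each halving would give a cost exponential in $h$. The next proposition pays only $2^{O(a^2)}$.

\begin{proposition}
\label{prop:phase}
Let $a\ge12$ be an integer with $h\le2^{a^2}$. A window of radius at most $m>0$ can be refined with $91a^2$ cuts at cost $(2K)^{91a^2}$ to a window of radius at most $2^{-a/2}m$.
\end{proposition}

\subsection{Depth vectors}

We set up the proof of Proposition~\ref{prop:phase}. Put
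\[
r=2^{15a},\quad J_{\max}=6a,\quad\Lambda=2^{90a^2+1},\quad q=90a^2+a+1,\quad H=\lceil ah\rceil.
\]
Let the given window have radius at most $m$ about $\sigma$, order at most $k-91a^2$, and length at least $(2K)^{91a^2}\ell$. Let $\ell_0=K^q\ell$. Observe that
\[
(a+1)+1+q\le91a^2,\qquad K^{a+1}(2r)^{J_{\max}}K^q\le(2K)^{91a^2}.
\]

Apply Lemma~\ref{lemma:zoom} with $a+1$ cuts. We get a window $(R,I)$ with $|I|\ge(2r)^{J_{\max}}\ell_0$, and a set $F$ with $\sigma^p(F)\le4m$, such that the radius on $[n]\setminus F$ is at most $2^{-a}m$. Put $\pi_i=\sigma_i^p/(10m)$ for $i\in F$. Since $x_i/\sigma_i\le2\theta(x_i/\sigma_i)+2$, all points of $(R,I)$ satisfy
\begin{equation}
\label{eq:start}
\pi(F)\le1,\qquad\sum_{i\in F}\pi_i\,x_i/\sigma_i\le1.
\end{equation}

Call a subwindow of $(R,I)$ \emph{settled} if it uses at most $q+1$ further cuts, has length at least $\ell$, and has radius at most $41\cdot2^{-a}m$ on $F$. A settled subwindow has radius at most $42\cdot2^{-a}m\le2^{-a/2}m$, as required. So we assume, for a contradiction, that \emph{there is no settled subwindow}.

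A \emph{depth vector} is an element $A$ of $\{0,\dots,H\}^F$. We say that $A$ is \emph{$\lambda$-attained} at a time $s\in I$ if some $x\in X\cap R$ with $t(x)=s$ satisfies
\begin{equation}
\label{eq:attained}
\sum_{i\in F}\pi_i\,2^{A_i}x_i/\sigma_i\le\lambda.
\end{equation}
This condition is preserved when $A$ decreases or $\lambda$ increases, and it is a single linear inequality in $x$. So the definition of a clock gives the following, where minima and maxima of vectors are taken coordinatewise:

\begin{quote}
$(*)$ If $A$ is $\lambda$-attained at time $s$ and $A'$ at time $s'$, then $\min(A,A')$ is $\lambda$-attained at $s$, at $s'$ and at all times between them.
\end{quote}

\begin{lemma}
\label{lemma:base}
Suppose that $A$ is $\lambda$-attained throughout an interval $J\subset I$, with $|J|\ge\ell_0$ and $\lambda+1\le\Lambda$. Then there is $E'\subset F$ with $\pi(E')>2^{-a}$ such that $A+\mathbf 1_{E'}$ is a depth vector that is $(\lambda+1)$-attained at some time of $J$.
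\end{lemma}

\begin{proof}
Let $W$ be the window obtained by adding the cut~\eqref{eq:attained} to $R$ and restricting the time to $J$. Let $\nu_i=2^{-A_i}\sigma_i$. The points of $W$ satisfy
\[
\sum_{i\in F}\nu_i^p\,\theta(x_i/\nu_i)\le\sum_{i\in F}\sigma_i^p\,(x_i/\nu_i+1)\le10m(\lambda+1)\le10m\Lambda.
\]
Apply Lemma~\ref{lemma:zoom} on $F$, about $\nu$, with $q$ cuts. We obtain $y$, $E$, and a subwindow of length at least $\ell$ whose radius on $F$ is at most $20\cdot2^{-a}m+\frac32\nu^p(E)$.

Let $E'=\{i\in E:A_i<H\}$. If $A_i=H$ then $\nu_i^p\le2^{-a}\sigma_i^p$, so
\[
\nu^p(E)\le10m\,\pi(E')+4\cdot2^{-a}m.
\]
The subwindow would thus be settled if $\pi(E')\le2^{-a}$. Hence $\pi(E')>2^{-a}$.

We have $\sum_{i\in E'}\pi_iy_i/\nu_i\le1$, and $y$ is a convex combination of points of $W$. So some point $x$ of $W$ has $\sum_{i\in E'}\pi_ix_i/\nu_i\le1$. Adding this to~\eqref{eq:attained} shows that $A+\mathbf 1_{E'}$ is $(\lambda+1)$-attained at time $t(x)$.
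\end{proof}

\subsection{Trading breadth for depth}

For nonnegative vectors indexed by $F$ define
\[
\Phi(D)=\sum_{i\in F}\pi_iD_i^{1/a},\qquad\text{and let}\qquad\varphi_j=2^{-a}(3/2)^j.
\]
The function $\Phi$ is increasing and concave. It grows when a vector spreads to new coordinates, and also when it gets much deeper on the same ones.

We compare what can be attained at the two ends of an interval. If the two ends lower mostly different coordinates, their union has a larger $\Phi$. If they lower mostly the same ones, $(*)$ lets us keep part of the common gain on the whole middle part and repeat.

\begin{lemma}
\label{lemma:doubling}
Let $0\le j\le J_{\max}$. Suppose that $A$ is $\lambda$-attained throughout an interval $J\subset I$, with $|J|\ge(2r)^j\ell_0$ and $\lambda+r^j\le\Lambda$. Then there is a family $\D$ of at most $2^j$ nonnegative integer vectors such that:
\begin{enumerate}
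\item For each $D\in\D$, $A+D$ is a depth vector that is $(\lambda+r^j)$-attained at some time of $J$.
\item $\Phi(\max\D)\ge\varphi_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
The case $j=0$ is Lemma~\ref{lemma:base}. Assume the statement for some $j<J_{\max}$, and let $A$, $\lambda$, $J$ satisfy the hypotheses for $j+1$. Split $J$ into consecutive intervals $J_1,\dots,J_{2r}$, each of length at least $(2r)^j\ell_0$.

We build vectors $0=C^0\le C^1\le\cdots$ such that $A+C^e$ is $(\lambda+er^j)$-attained at some time of $J$ and, if $e<r$, throughout $J_{e+1}\cup\dots\cup J_{2r-e}$. Suppose that $C=C^e$ has been built, with $e<r$. If $\Phi(C)\ge\varphi_{j+1}$, the family $\{C\}$ proves the lemma. So assume $\Phi(C)<\varphi_{j+1}$.

Apply the inductive hypothesis to $A+C$ on $J_{e+1}$ and on $J_{2r-e}$. This is allowed because $\lambda+(e+1)r^j\le\lambda+r^{j+1}\le\Lambda$. Call the two families $\D$ and $\D'$, and let $M=\max\D$ and $M'=\max\D'$. If $\Phi(\max(M,M'))\ge\varphi_{j+1}$, the family $\{C+D:D\in\D\cup\D'\}$ proves the lemma.

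Otherwise, let $G=\min(M,M')$. The identity $\Phi(\max(M,M'))+\Phi(G)=\Phi(M)+\Phi(M')$ gives
\[
\Phi(G)\ge2\varphi_j-\varphi_{j+1}=\varphi_j/2.
\]
Since $\Phi(6^aG)=6\Phi(G)\ge2\varphi_{j+1}$, concavity and monotonicity yield
\[
\Phi(C+G)-\Phi(C)\ge\frac{\Phi(C+6^aG)-\Phi(C)}{6^a}\ge\frac{\varphi_{j+1}}{6^a}.
\]
In each coordinate, $G$ agrees with $\min(D,D')$ for at least one of the at most $4^j$ pairs $(D,D')\in\D\times\D'$. So the increments $\Phi(C+\min(D,D'))-\Phi(C)$ of all these pairs add up to at least $\Phi(C+G)-\Phi(C)$. Choose the pair with the largest increment and set $C^{e+1}=C+\min(D,D')$. As $4^j6^a\le r$, we have
\[
\Phi(C^{e+1})-\Phi(C^e)\ge\varphi_{j+1}/r.
\]
By $(*)$, the vector $A+C^{e+1}$ is $(\lambda+(e+1)r^j)$-attained from a time in $J_{e+1}$ up to a time in $J_{2r-e}$, as required.

If the construction has not ended before, we reach $C^r$. It has $\Phi(C^r)\ge\varphi_{j+1}$, and $\{C^r\}$ proves the lemma.
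\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:phase}]
By~\eqref{eq:start}, the zero vector is $1$-attained throughout $I$. Also $1+r^{J_{\max}}\le\Lambda$. Lemma~\ref{lemma:doubling} with $j=J_{\max}$ gives a depth vector $M=\max\D$ with
\[
\Phi(M)\ge2^{-a}(3/2)^{6a}>2^{2a}.
\]
On the other hand $H\le2ah\le2^{2a^2}$, so $\Phi(M)\le H^{1/a}\le2^{2a}$. This contradiction shows that a settled subwindow exists.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:clock}]
About the vector with all coordinates equal to $2n^h$, the given window has radius at most $n(2n^h)^p\le2n^2$. Apply Proposition~\ref{prop:phase}
\[
N=\Big\lceil\frac2a\log(200n^2)\Big\rceil\le\frac{7\log n}{a}
\]
times. The total number of cuts, including the initial one, is at most $1+91a^2N\le k$, and the total cost is at most $(2K)^k$. We get a window of length at least four and radius at most $1/100$ about some $\sigma$.

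Let $x$ be one of its points. If $\sigma_i<1/4$ for some $i$, then $x_i\ge1$ gives $\theta(x_i/\sigma_i)\ge1/(4\sigma_i)$. Hence $\sigma_i^p\theta(x_i/\sigma_i)\ge1/4$, which is impossible. So $\sigma_i^p\ge1/2$ and $\theta(x_i/\sigma_i)\le1/50$ for every $i$. This puts $\sqrt{x_i/\sigma_i}$ between $6/7$ and $8/7$. Any two points of the window therefore differ by a factor at most $16/9$ in each coordinate, and the window is narrow.
\end{proof}

\section{From tolerances to exact diameters}
\label{sec:exact}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $a=\max\{12,\lceil\sqrt{\log h}\,\rceil\}$. If $a>\log n$, Lemma~\ref{lemma:links} already gives $\diam G_\delta\le n^{1+a}$. Otherwise take $k$ as in Theorem~\ref{thm:clock} and consider the clock of Theorem~\ref{thm:reduction}. It has no narrow window of length at least four, so its window of order one has length less than $4(2K)^k$. Hence
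\[
\diam G_\delta\le2^{k+3}n\cdot4(2K)^k=n^{O(a)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro:slack}]
Scale each $s_i$ that is positive at some vertex so that its maximum over the vertices is one. Then every positive slack at a vertex is at least $1/\Gamma$. Take $\delta=1/(2\Gamma)$. The minimum of a sum of slacks is attained at a vertex, so it is either zero or greater than $\delta$. Thus $G_\delta=G_0$. Adjacent nodes of $G_0$ define equal or adjacent vertices of $P$, so the diameter of $P$ is at most that of $G_\delta$. Finally,
\[
h\le3+\frac{\log\Gamma}{\log n}\le\Big(2+\frac{\log\Gamma}{\log n}\Big)^2.
\]

For the second statement we use the reduction of Klee and Walkup~\cite{KW}. If the number of facets is less than twice the dimension, two given vertices share a facet. Passing to that facet does not increase the number of facets minus the dimension. Repeating this, we put the two vertices in a face with at most $2(n-d)$ facets, whose slack ratio is at most $\Gamma$. Apply the first statement to that face, repeating inequalities so as to have exactly $2(n-d)$.
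\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro:bits}]
At the vertex with basis $B$, the slack of the $i$-th inequality is
\begin{equation}
\label{eq:cramer}
\pm\det(A\,|\,b)_{B\cup\{i\}}\big/\det A_B\qquad(i\notin B),
\end{equation}
where the subscripts select rows. In part 1 this number is zero or lies in $[1/\Delta,\Delta]$. So $\Gamma\le\Delta^2$ and Corollary~\ref{coro:slack} applies.

In part 2, the numerators in~\eqref{eq:cramer} are linear forms in $b$ with integer coefficients of absolute value at most $\Delta_0=(\sqrt d\,2^L)^d$. Their signs, taken over all bases $B$, determine the feasible bases and the sets $T(v)$ of all vertices. They therefore determine the graph of $P$.

Require each form to be $\ge1$, $=0$ or $\le-1$, according to its sign at $b$. A positive multiple of $b$ solves this system. By Cramer's rule on a minimal face of its solution set, and after clearing denominators, there is an integer vector $b'$ with the same signs and with entries of absolute value at most $n!\,\Delta_0^n$. The minors of $(A\,|\,b')$ have logarithm $O(n^2(L+\log n))$. Part 1 applied to $b'$ gives the result.
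\end{proof}

\end{document}
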